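\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ord}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Unique Continuation Beyond Quasianalyticity]{Unique Continuation for Elliptic Operators with Non Quasianalytic Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how regular the coefficients of an elliptic operator must be for ellipticity alone to imply unique continuation. We work in the classes defined by the bounds $C^k k!(\log k)^{\beta k}$, which are quasianalytic only for $\beta\le1$. We prove strong unique continuation for every elliptic system up to an explicit $\beta>1$ depending on its order and size, and we construct counterexamples that lie in all the Gevrey classes. For scalar operators of order four in dimension at least four, the two results match: unique continuation holds if and only if $\beta\le 3/2$. The proofs use a Carleman estimate whose weight skips the complex characteristics, and a superposition of Gaussian beams with holomorphic cut-off functions.
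\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is unique continuation for a linear elliptic equation, or square system, in a connected open set $\Omega\subset\R^n$,
\begin{equation}\label{eq}
Pu=\sum_{|\alpha|\le m}a_\alpha(x)D^\alpha u=0,\qquad D=-i\partial .
\end{equation}
The operator has the {\it weak} unique continuation property if no non-trivial solution vanishes on a non-empty open set, and the {\it strong} one if no non-trivial solution vanishes to infinite order at a point.

\medskip
Both properties hold when the coefficients are analytic. For smooth coefficients, the weak one holds if the complex characteristics are simple \cite{Cal}, although the strong one may fail \cite{Al}. Without a condition on the characteristics even the weak one fails, as Pli\'s \cite{Pl} showed with an operator of order four. This leaves the problem of locating the transition between the analytic and the smooth case. Starting with Lerner \cite{Le}, strong unique continuation has been proved for Gevrey coefficients of index close to $1$ in several situations: operators of order two \cite{Le,CGT}, their products \cite{CK}, and some equations and systems in the plane \cite{IK,KNS}. For a general elliptic operator, however, the only positive results we know of concern quasianalytic coefficients, for which the solutions are themselves quasianalytic \cite{Fr,Fu}. In the other direction, there are counterexamples in each Gevrey class for the wave operator (see \cite{Ho2,FLL2}), but we know of no such result for elliptic operators.

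\medskip
Here we show that the transition takes place strictly beyond quasianalyticity and strictly before the Gevrey classes, and we locate it exactly at order four. Let $\E^\beta$ be the class of functions whose derivatives of order $k$ are locally bounded by $C^{k+1}k!(\log(k+e))^{\beta k}$. It is contained in every Gevrey class of index $s>1$, and it contains cut-off functions when $\beta>1$. Let $\beta^*(2r)$ be the supremum of those $\beta$ for which all scalar elliptic operators of order $2r\ge4$ with coefficients in $\E^\beta$ have the unique continuation property, weak or strong. In dimension $n\ge 4$, we obtain
$$
1+\frac1{2^r-2}\le\beta^*(2r)\le1+\frac1{2r-2},\qquad\mbox{so that}\quad\beta^*(4)=\frac32 .
$$
The uniqueness theorem includes the endpoint, and it holds for systems and in all dimensions (see Theorems \ref{main} and \ref{counter}).

\medskip
Let us describe the mechanism. At frequency $\tau$, a function of $\E^\beta$ behaves as if it were holomorphic in a strip of width $\rho=(\log\tau)^{-\beta}$. If nothing else is used, the rate of decay of a solution can double across each layer of thickness $\rho$. It stays finite when $\sum j^{-\beta}$ diverges, which is the quasianalytic case. But on the scale $\rho$ the coefficients are also constant up to $\ord(\rho)$. We deduce from this that, for double characteristics, a doubling requires the much larger thickness $\rho^{2/3}$. The relevant series becomes $\sum j^{-2\beta/3}$.

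\medskip
To prove this, we use exponential weights in phase space, as in analytic microlocal analysis \cite{Sj}, but with a gradient of size $\rho$ only in the frequency variable. Arguments of analytic type for non-analytic coefficients, on scales that shrink with the frequency, are used in \cite{FLM}. Carleman weights depending on the frequency go back to \cite{Ta}, and are applied to Gevrey coefficients in \cite{FLL1}. Our specific difficulty is that the characteristic roots may cross in an arbitrary way, so that no positive commutator is available. We replace it by a maximum principle in which the slope of the weight is one of the variables.

\medskip
The argument thus has three parts:
\begin{enumerate}
\item Construction of a small Lipschitz function of the phase space point and of the slope, which is concave in the slope near the characteristic set.
\item Proof of a Carleman estimate with a subexponential loss, and of the uniqueness theorem.
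\item Construction of a solution whose rate of decay blows up.
\end{enumerate}

\medskip
In Point 1 we add one bump for each root of the symbol and of its successive derivatives, in the spirit of Catlin's bounded functions with large Hessian \cite{Cat}. In Point 2, the concavity forces the maximum of a weighted Fourier transform to be reached where the symbol is invertible, with a bound that lets us freeze the coefficients. The strong property then comes, as in \cite{Le}, from the fast decay of the flat functions of the class.

\medskip
Point 3 follows the classical scheme of gluing solutions of increasing frequencies \cite{Pl,Ho1}, with beams tangent to the level surfaces as in \cite{AB,Ho2}. Compactly supported cut-off functions of the required width are too large in $\E^\beta$. We use holomorphic ones instead, and we obtain the coefficients from a B\'ezout identity.

\medskip
The results are stated in \S2. Point 1 occupies \S3, Point 2 occupies \S4 and \S5, and Point 3 is carried out in \S6. Two elementary estimates in $\E^\beta$ are proved in the Appendix.

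\section{Assumptions and Main Results}

Let $n\ge2$ and $m\ge1$, and let the $a_\alpha$ in \eqref{eq} be complex $N\times N$ matrices. We set
$$
p(x,\zeta)=\sum_{|\alpha|=m}a_\alpha(x)\zeta^\alpha,\qquad q=\det p,\qquad d=mN .
$$
The first assumption is ellipticity.
\begin{itemize}
\item[{\bf (A1)}] $q(x,\xi)\ne0$ for all $x\in\Omega$ and $\xi\in\R^n\setminus\{0\}$.
\end{itemize}

The second one introduces an integer $r\ge2$.
\begin{itemize}
\item[{\bf (A2)}] For $x\in\Omega$ and linearly independent $\xi,\theta\in\R^n$, the roots of $\lambda\mapsto q(x,\xi+\lambda\theta)$ have multiplicity at most $r$.
\end{itemize}

This is no restriction on $P$, since (A2) holds for every $r\ge d$. If $n\ge3$, it holds for every $r\ge d/2$. Indeed, $\xi$ can then be joined to $-\xi$ in $\R^n\setminus\R\theta$, so that each of the half-planes $\pm\im\lambda>0$ contains $d/2$ roots.

For $\beta>0$, we set
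$$
g_k=(\log(k+e))^\beta,\qquad M_k=k!\,g_k^k .
$$
We denote by $\E^\beta(\Omega)$ the space of smooth $f$ such that, on each compact set, $|\partial^\alpha f|\le C^{|\alpha|+1}M_{|\alpha|}$ for some $C$ and all $\alpha$. By the Denjoy--Carleman theorem, this class is quasianalytic for $\beta\le1$ and has partitions of unity for $\beta>1$.
\begin{itemize}
\item[{\bf (A3)}] The entries of all the $a_\alpha$ belong to $\E^\beta(\Omega)$.
\end{itemize}

We shall use the following regularity theorem \cite{Fr,Fu}.

\begin{thm}[Friedman, F\"urd\"os]\label{reg}
Under {\rm (A1)} and {\rm (A3)}, every distribution solution of \eqref{eq} belongs to $\E^\beta(\Omega)$.
\end{thm}

In \cite{Fu} this is proved for systems whenever $M_k/k!$ is logarithmically convex, $(M_k/k!)^{1/k}\to\infty$ and $M_{j+k}\le C^{j+k}M_jM_k$. Our sequence has these three properties.

Our first main result is the following.

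\begin{thm}\label{main}
Assume {\rm (A1)--(A3)}, with
$$
\beta\le\beta_r:=1+\frac1{2^r-2}.
$$
If a solution of \eqref{eq} vanishes to infinite order at a point of $\Omega$, then it vanishes identically.
\end{thm}

For the second one, let $n\ge4$, denote the first four coordinates by $(t,x,y_1,y_2)$, and set
\begin{equation}\label{P0}
P_0=\Delta^r+(\partial_x\partial_{y_1}-\partial_t\partial_{y_2})\partial_{y_1}^{2r-2}.
\end{equation}
This operator is elliptic, because the symbol of its second term is at most $\frac12|\xi|^{2r}$ in modulus.

\begin{thm}\label{counter}
Let $n\ge4$, $r\ge2$ and $\beta>1+\frac1{2r-2}$. There exist a connected neighborhood $\Omega$ of $0$ and complex-valued functions $u,c_\gamma\in\E^\beta(\Omega)$ such that
$$
P_0u=\sum_{\gamma\in\{0,1\}^2}c_\gamma D_y^\gamma u,\qquad\operatorname{supp}u=\Omega\cap\{t+x^2/2\ge0\}.
$$
\end{thm}

For $r=2$, the two theorems give the following.

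\begin{cor}
Let $n\ge4$. If $\beta\le3/2$, every scalar elliptic operator of order four with coefficients in $\E^\beta$ has the strong unique continuation property. If $\beta>3/2$, there is such an operator without the weak one. In particular, unique continuation fails for an elliptic operator whose coefficients lie in all the Gevrey classes of index $s>1$.
\end{cor}

\begin{rem}
Theorem \ref{main} applies, for instance, to the system of anisotropic elasticity in $\R^3$, with $\beta=7/6$. By Theorem \ref{counter}, no single $\beta>1$ works for all orders.
\end{rem}

\begin{rem}
For $r\ge3$ there is a gap between the two theorems, and we do not determine the critical value. Nor do we claim that $3/2$ is optimal in dimensions $2$ and $3$.
\end{rem}

\section{Construction of the Weight}

Let $Z$ be a compact convex subset of a Euclidean space, and let $q(z,\lambda)$ be a polynomial of degree $d$ in $\lambda$ whose coefficients are $C^1$ functions of $z\in Z$. We write $q_k=\partial_\lambda^kq$. We assume that, for some $A\ge1$, the coefficients and their gradients are bounded by $A$, the leading coefficient is at least $1/A$ in modulus, and
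\begin{equation}\label{mult}
\max_{k\le r}|q_k(z,\sigma-i\mu)|\ge1/A\qquad\mbox{for } z\in Z,\ \sigma\in\R,\ |\mu-1|\le1/2 .
\end{equation}

\begin{lem}\label{weight}
There is a constant $C_0=C_0(A,d,r)$ such that, for $0<\delta\le1/C_0$, there exists a real function $G(z,\mu)$ on $Z\times\R$, smooth in $\mu$, with the following properties.
\begin{description}
\item[(i)] $|G|\le C_0\delta^2$, $|\partial_\mu G|\le C_0\delta$, and $|G(z,\mu)-G(z',\mu)|\le C_0\delta|z-z'|$.
\item[(ii)] If $|\mu-1|\le1/2$ and $\partial_\mu^2G(z,\mu)\ge-1$, then
$$
|q(z,\sigma-i\mu)|\ge\delta^{2^r-1}/C_0\qquad\mbox{for all }\sigma\in\R .
$$
\end{description}
\end{lem}

\begin{proof}
Fix $\chi\in C_0^\infty(\R)$ with $\chi''=-3$ on $[-1,1]$ and $\chi''\le d^{-2}$ everywhere. (Choose $\chi''$ even, compactly supported and of integral zero.) We set
\begin{equation}\label{defG}
G(z,\mu)=\sum_{k=0}^{d-1}\ \sum_{\lambda:\,q_k(z,\lambda)=0}w^2\chi\Big(\frac{\mu+\im\lambda}{w}\Big),\qquad w=\delta|q_{k+1}(z,\lambda)|,
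\end{equation}
where the terms with $w=0$, which come from the multiple roots, are taken to be $0$. There are at most $d^2$ terms, and all the roots lie in a fixed disc. Hence $w=\ord(\delta)$, which gives the first two bounds in (i).

A simple root of $q_k$ is locally a $C^1$ function of $z$, and
$$
|\nabla\lambda|\le C/|q_{k+1}|=C\delta/w,\qquad|\nabla w|\le C\delta(1+|\nabla\lambda|).
$$
The gradient of the corresponding term is thus at most $Cw(|\nabla\lambda|+|\nabla w|)\le C\delta$. Along a segment of $Z$, the roots of $q_k$ can be labelled continuously. Each term of \eqref{defG} is then a continuous function on the segment, which has a derivative $\ord(\delta)$ where $w\ne0$ and vanishes elsewhere. It is therefore Lipschitz with constant $\ord(\delta)$, and (i) is proved.

If one simple root satisfies $|\mu+\im\lambda|\le w$, then $\partial_\mu^2G\le-3+1=-2$. So, under the hypothesis of (ii), and with $\lambda_0=\sigma-i\mu$, we have
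\begin{equation}\label{away}
|\lambda_0-\lambda|\ge\delta|q_{k+1}(\lambda)|\qquad\mbox{for every root $\lambda$ of $q_k$, }\ k<d .
\end{equation}
We may assume that $\sigma$ is bounded, since $|q|\ge1$ for large $|\sigma|$. Let $\lambda$ be a root of $q_k$ closest to $\lambda_0$, and let $\varrho=|\lambda_0-\lambda|$. For small $\delta$, \eqref{away} gives
$$
|q_{k+1}(\lambda_0)|\le|q_{k+1}(\lambda)|+C\varrho\le2\varrho/\delta .
$$
On the other hand, the partial fraction expansion of $q_k'/q_k$ gives $\varrho|q_{k+1}(\lambda_0)|\le d|q_k(\lambda_0)|$. Thus $\delta|q_{k+1}(\lambda_0)|^2\le2d|q_k(\lambda_0)|$. In other words, the numbers $Y_k=\delta|q_k(\lambda_0)|/2d$ satisfy $Y_k\ge Y_{k+1}^2$. By \eqref{mult}, $Y_k\ge\delta/2dA$ for some $k\le r$. Hence $Y_0\ge(\delta/2dA)^{2^r}$, which is (ii).
\end{proof}

\section{The Carleman Estimate}

In this section and the next one, $\beta=\beta_r$. We write $y=(y',t)\in\R^{n-1}\times\R$ and $B=\{|y|\le1/2\}$. We denote by $\hat f(\eta,t)$ the Fourier transform with respect to $y'$, and by $\|\cdot\|$ the $L^2$ norm.

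Let $\cP$ be a family of operators of the form \eqref{eq}, which satisfy (A1) and (A2) on $B$, and whose coefficients form a compact set in the $C^\infty(B)$ topology. For large $\tau$, we set
$$
h=1/\tau,\qquad K=\tfrac14\log\tau,\qquad\psi(t)=t-Kt^2/2 .
$$

\begin{prop}\label{carleman}
There exist $\varepsilon,C>0$, depending only on $\cP$, such that for every $C_*$ there is a $\tau_0$ with the following property. If the coefficients $a$ of $P\in\cP$ satisfy
\begin{equation}\label{small}
|\partial^\alpha a|\le C_*\varepsilon^{|\alpha|}M_{|\alpha|}\quad\mbox{on $B$, for all }\alpha,
\end{equation}
then, for $\tau\ge\tau_0$ and all smooth $v$ supported in $\{|y|<1/8,\ |t|<1/4K\}$,
\begin{equation}\label{carl}
\|e^{-\tau t}v\|\le e^{C\tau/K^\beta}\|e^{-\tau\psi}Pv\| .
\end{equation}
\end{prop}

The rest of the section is the proof of this proposition. We introduce a constant $A_0$, which will be fixed in \S\ref{invert} in terms of $\cP$. The constants denoted by $c$, $C$, $C_0$, $C_1$, $R$ depend neither on $A_0$ nor on $C_*$, and $\tau$ is always assumed large enough.

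\subsection{The Maximum Point}
Choose $R$ such that $|q(x,\zeta)|\ge c|\zeta|^d$ for $x\in B$, $|\zeta|\ge R$ and $|\im\zeta|\le2$. We apply Lemma \ref{weight} to $q(x,\xi,\lambda)$ on
$$
Z=\{(x,\xi)\in\R^n\times\R^{n-1}\,;\ |x|\le1/4,\ |\xi|\le R\}.
$$
The left-hand side of \eqref{mult} does not vanish, by (A2) if $\xi\ne0$ and by (A1) if $\xi=0$. By compactness, one constant $A$ serves for all of $\cP$. We take
$$
\delta=(A_0/K)^{\beta-1},\qquad\rho=C_0\delta/K=C_0A_0^{\beta-1}K^{-\beta}.
$$
Since $(\beta-1)(2^r-2)=1$, we have
\begin{equation}\label{balance}
\rho\,\delta^{1-2^r}=C_0/A_0 .
\end{equation}
We extend $G$ to all $(x,\xi)$ by composing it with the nearest point projection onto $Z$, and we set
$$
F(x,\xi,\mu)=K^{-1}\big((\mu-1)^2/2+G(x,\xi,\mu)\big).
$$

Define
$$
T_{x,\xi,\mu}f(t)=\int e^{-i\tau y'\cdot\xi-\tau|y-x|^2/2-\tau\mu t}f(y',t)\,dy',
$$
and, with $v_\alpha=(hD)^\alpha v$,
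$$
\cN(x,\xi,\mu)^2=\sum_{|\alpha|\le m}\|T_{x,\xi,\mu}v_\alpha\|^2,\qquad\|v\|_*=\sum_{|\alpha|\le m}\|e^{-\tau t}v_\alpha\| .
$$
We may assume $v\ne0$. The continuous function $\cN e^{-\tau F}$ tends to $0$ at infinity, so it has a positive maximum at some point $(x_0,\xi_0,\mu_0)$. We write $\cN_0$ and $T_0$ for $\cN$ and $T$ at this point.

The parameter $\mu$ enters $T$ only through the factor $e^{-\tau\mu t}$. Hence $\mu\mapsto\log\cN(x_0,\xi_0,\mu)$ is smooth and convex, and its derivative is at most $\tau/4K$ in modulus. At the maximum point, this gives $|\partial_\mu F|\le1/4K$ and $\partial_\mu^2F\ge0$. Therefore
$$
|\mu_0-1|\le1/4+C_0\delta\le1/2,\qquad\partial_\mu^2G(x_0,\xi_0,\mu_0)\ge-1 .
$$
Suppose that $|x_0|\le1/4$. Using Lemma \ref{weight} (ii) for $|\zeta|\le R$, and the choice of $R$ otherwise, we obtain
\begin{equation}\label{ell}
|q(x_0,\zeta)|\ge c\,\delta^{2^r-1}|\zeta|^d\qquad\mbox{for }\zeta=(\xi_0,\sigma-i\mu_0),\ \sigma\in\R .
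\end{equation}
Wherever $x_0$ is, maximality and Lemma \ref{weight} (i) also give, for all $(x,\xi)$,
\begin{align}
\cN(x,\xi,\mu_0)&\le\cN_0\exp\big(\tau\rho\min(1,|x-x_0|+|\xi-\xi_0|)\big),\label{max1}\\
\cN(x,\xi,1)&\le\cN_0\exp\big(\tau\rho-\tau(\mu_0-1)^2/2K\big).\label{max2}
\end{align}

\subsection{Freezing the Coefficients}
In this subsection and the next one, we assume $|x_0|\le1/4$.

\begin{lem}\label{freeze}
For $|\alpha|\le m$, $1\le j\le n$ and $\xi\in\R^{n-1}$, one has
\begin{equation}\label{moment}
\|T_{x_0,\xi,\mu_0}((y_j-x_{0,j})v_\alpha)\|\le C\rho\,\cN_0\,e^{\tau\rho\min(1,|\xi-\xi_0|)} .
\end{equation}
Moreover, if \eqref{small} holds with $\varepsilon$ small enough in terms of $A_0$ and $\cP$, then
\begin{equation}\label{frozen}
\Big\|\sum_{|\alpha|=m}a_\alpha(x_0)T_0v_\alpha\Big\|\le C\rho\,\cN_0+h^m\|T_0Pv\| .
\end{equation}
\end{lem}

\begin{proof}
Consider the entire function with values in $L^2(\R)$,
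$$
\Theta(z)=T_{x_0,\xi,\mu_0}\big(e^{\tau z(y_j-x_{0,j})}v_\alpha\big).
$$
The real part of $z$ translates $x_0$ by $(\re z)e_j$ and produces a factor $e^{\tau(\re z)^2/2}$. The imaginary part produces a factor of modulus one and, if $j<n$, translates $\xi$ by $-(\im z)e_j$. By \eqref{max1},
$$
\|\Theta(z)\|\le e^{\tau|z|^2/2+2\tau\rho|z|}\,\cN_0\,e^{\tau\rho\min(1,|\xi-\xi_0|)}.
$$
The first factor is bounded on the circle $|z|=1/\tau\rho$, because $\tau\rho^2\ge1$. Cauchy's inequality for $\Theta'(0)$ gives \eqref{moment}.

Fix $\beta'\in(1,\beta)$ and $\chi\in\E^{\beta'}$, supported in the interior of $B$, with $\chi=1$ for $|y|\le1/8$. It satisfies a bound of the form \eqref{small} for every $\varepsilon$. On the support of $v$, we have $a_\alpha(y)-a_\alpha(x_0)=\sum_j(y_j-x_{0,j})f_{\alpha,j}(y)$, where
$$
f_{\alpha,j}(y)=\chi(y)\int_0^1(\partial_ja_\alpha)(x_0+s(y-x_0))\,ds .
$$
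Let $f$ be one of the $f_{\alpha,j}$ or of the $\chi a_\alpha$. Then $\|f\|_{C^n}\le C$. Since $M_{k+1}\le C2^kM_k$ and $\binom kjM_jM_{k-j}\le M_k$, its derivatives of order $k$ are bounded by $C_*'(4\varepsilon)^kM_k$, with $C_*'$ independent of $k$, $x_0$ and $P$. For $\varepsilon$ small, Lemma \ref{fourier} gives
\begin{equation}\label{wiener}
\int\sup_t|\hat f(\eta,t)|\,e^{\rho\min(\tau,|\eta|)}d\eta\le C .
\end{equation}
Now, for any test function $\phi$,
$$
T_0(f\phi)(t)=(2\pi)^{1-n}\int\hat f(\eta,t)\,T_{x_0,\xi_0-h\eta,\mu_0}\phi(t)\,d\eta .
$$
With \eqref{moment} and \eqref{wiener}, this gives $\|T_0((a_\alpha-a_\alpha(x_0))v_\alpha)\|\le C\rho\,\cN_0$. With \eqref{max1} and \eqref{wiener}, it gives $\|T_0(a_\alpha v_\alpha)\|\le C\cN_0$. Since $h^mPv=\sum h^{m-|\alpha|}a_\alpha v_\alpha$ and $h\le\rho$, \eqref{frozen} follows.
\end{proof}

\subsection{Inversion of the Symbol}\label{invert}
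Let $W_\alpha(\sigma)$ be the unitary Fourier transform of $T_0v_\alpha$ with respect to $t$, normalized so that $hD_t$ becomes $\sigma$. With $\zeta$ as in \eqref{ell}, we set
$$
\cR(\sigma)=\sum_{|\alpha|<m}\sum_{j=1}^n|W_{\alpha+e_j}-\zeta_jW_\alpha|+\Big|\sum_{|\alpha|=m}a_\alpha(x_0)W_\alpha\Big| .
$$
The difference $W_{\alpha+e_j}-\zeta_jW_\alpha$ is the Fourier transform of $-iT_0((y_j-x_{0,j})v_\alpha)$. Thus Lemma \ref{freeze} gives $\|\cR\|\le C\rho\,\cN_0+h^m\|T_0Pv\|$.

For fixed $\sigma$, choose $j$ with $|\zeta_j|$ maximal, so that $|\zeta_j|\ge\mu_0\ge1/2$. For $|\gamma|=m-1$ and all $l$, we have $W_{\gamma+e_l}=(\zeta_l/\zeta_j)W_{\gamma+e_j}+\ord(\cR)$. By iteration,
$$
W_\alpha=(\zeta/\zeta_j)^\alpha W_{me_j}+\ord(\cR)\qquad\mbox{for }|\alpha|=m,
$$
and therefore $p(x_0,\zeta/\zeta_j)W_{me_j}=\ord(\cR)$. By \eqref{ell} and Cramer's rule, $|W_\alpha|\le C\delta^{1-2^r}\cR$ for $|\alpha|=m$. The same bound follows for $|\alpha|<m$ from $W_\alpha=\zeta_j^{-1}W_{\alpha+e_j}+\ord(\cR)$. Integrating in $\sigma$, we get
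$$
\cN_0\le C_1\delta^{1-2^r}\big(\rho\,\cN_0+h^m\|T_0Pv\|\big).
$$
We now fix $A_0=2C_0C_1$, and this fixes $\varepsilon$. By \eqref{balance}, the first term can be absorbed, and
\begin{equation}\label{N0}
\cN_0\le\rho^{-1}h^m\|T_0Pv\|\le C\|e^{-\tau\mu_0t}Pv\| .
\end{equation}

\subsection{End of the Proof}
If $|x_0|>1/4$, then $|y-x_0|\ge1/8$ on the support of $v$, and $\cN_0\le Ce^{-\tau/128+\tau/8K}\|v\|_*$. Otherwise we have \eqref{N0}. Since $\mu_0t+(\mu_0-1)^2/2K\ge\psi(t)$, in both cases \eqref{max2} gives, for all $(x,\xi)$,
\begin{equation}\label{sup}
\cN(x,\xi,1)\le Ce^{\tau\rho}\|e^{-\tau\psi}Pv\|+e^{-\tau/200}\|v\|_* .
\end{equation}
Let $\phi=e^{-\tau t}v$. Then $\hat\phi(\tau\xi,\cdot)=(\tau/2\pi)^{n/2}\int T_{x,\xi,1}v\,dx$, and the region $|x|\ge1$ contributes $\ord(e^{-\tau/10})\|\phi\|$ to this expression. For fixed $R'$, the norm $\|1_{|hD'|\le R'}\phi\|$ is therefore at most $\tau^n$ times the right-hand side of \eqref{sup}. Also, $\|1_{|hD'|>R'}\phi\|\le\|v\|_*/R'$. Finally, the usual elliptic estimate and interpolation give
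$$
\|v\|_*\le C\big(h^m\|e^{-\tau t}Pv\|+\|\phi\|\big).
$$
We fix $R'$ large and recall that $\psi(t)\le t$. Then $\|v\|_*\le e^{2\tau\rho}\|e^{-\tau\psi}Pv\|$ for large $\tau$, and Proposition \ref{carleman} is proved. \qed

\section{Proof of Theorem \ref{main}}

The classes increase with $\beta$, so we may take $\beta=\beta_r\le3/2$. The set of points where $u$ vanishes to infinite order is closed. It is thus enough to show that, if $0$ is such a point, then $u=0$ near $0$.

By Theorem \ref{reg} and Taylor's formula, $|u(x)|\le C(C|x|g_k)^k$ near $0$, for all $k$. Taking the largest $k$ with $C|x|g_k\le1/e$, we obtain
\begin{equation}\label{flat}
|u(x)|\le C\exp\big(-\exp(c|x|^{-1/\beta})\big).
\end{equation}

For small $R>0$ and an orthogonal matrix $O$, consider the chart
\begin{equation}\label{chart}
X(y)=R\,O(y',\,1+t-|y'|^2),\qquad y=(y',t)\in B .
\end{equation}
We have $|X|^2/R^2=(1+t)^2-|y'|^2(1+2t-|y'|^2)$. Hence $|X|\le2R$ on $B$, and
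\begin{equation}\label{radius}
|X(y)|\le R(1+t-|y'|^2/4)\qquad\mbox{for }|y|\le1/8 .
\end{equation}
Let $P_{R,O}$ be the operator $R^mP$ written in this chart. Its coefficients are sums of terms $R^{m-|\alpha|}a_\alpha(X(y))$ multiplied by polynomials in $(y',O)$. They extend continuously to $R=0$, and (A1) and (A2) still hold there. The $P_{R,O}$, with $R$ in a small interval $[0,R_1]$, thus form a family $\cP$ as in \S4. Let $\varepsilon$ be given by Proposition \ref{carleman}. By Lemma \ref{rescale}, there are $R_0\le R_1$ and $C_*$ such that \eqref{small} holds for all $R\le R_0$.

Suppose that $u(x_1)\ne0$ for some $|x_1|<R_0/4$. For $L\ge1$, the function
$$
|u(x)|\exp\big(\exp(L|x|^{-1/2})\big),\qquad0<|x|\le R_0,
$$
tends to $0$ at the origin, by \eqref{flat} and because $1/\beta>1/2$. Let $x_L$ be a point where it is maximal, and let $R=|x_L|$. Comparison with its value at $x_1$ shows that $R\le R_0/2$ for large $L$. Choose $O$ such that $X(0)=x_L$, and set
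$$
U=\frac{u\circ X}{|u(x_L)|},\qquad\lambda=LR^{-1/2},\qquad\Phi(t)=e^\lambda-\exp\big(\lambda(1+t)^{-1/2}\big).
$$
The function $\Phi$ is increasing and concave. By maximality and \eqref{radius},
$$
P_{R,O}U=0,\qquad|U(0)|=1,\qquad|U(y)|\le e^{\Phi(t-|y'|^2/4)}\quad\mbox{for }|y|\le1/8 .
$$

We take $\tau=\Phi'(0)=\lambda e^\lambda/2$. As $L\to\infty$, we have $\tau\to\infty$ and $\lambda/K\to4$. Hence $\Phi'(\theta/K)/\tau\to e^{-2\theta}$, uniformly for $|\theta|\le1/4$. It follows that $\tau/2\le\Phi'(t)\le2\tau$ for $|t|\le1/4K$, and that
\begin{equation}\label{gain}
\frac K\tau(\Phi-\tau\psi)\Big(\frac\theta K\Big)\longrightarrow\frac{1-e^{-2\theta}}2-\theta+\frac{\theta^2}2\le-\frac{\theta^2}{10}.
\end{equation}
By concavity, $\Phi(t-|y'|^2/4)\le\Phi(t)-\tau|y'|^2/8$ for these $t$. The right-hand side varies by $\ord(1)$ on balls of radius $h$. Interior elliptic estimates on such balls give $\|U\|_{L^2(|y|<h)}\ge c\,\tau^{-n/2}$ and, for $|\alpha|\le m$,
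\begin{equation}\label{derU}
|\partial^\alpha U|\le C\tau^me^{\Phi(t)-\tau|y'|^2/8}\qquad\mbox{for }|t|\le1/5K,\ |y'|\le1/10 .
\end{equation}

Let $\chi\in C_0^\infty((-\frac15,\frac15))$ be equal to $1$ on $[-\frac18,\frac18]$, and set $v=\chi(Kt)\chi(2|y'|)U$. On the support of $P_{R,O}v$, either $K|t|\ge1/8$ or $|y'|\ge1/16$. By \eqref{gain} and \eqref{derU}, $\|e^{-\tau\psi}P_{R,O}v\|\le e^{-c\tau/K}$ for large $L$. Then \eqref{carl} gives
$$
c\,\tau^{-n/2}\le\exp\big(C\tau/K^\beta-c\tau/K\big).
$$
Since $\beta>1$, this is false for large $L$. Thus $u=0$ for $|x|<R_0/4$, and the theorem is proved. \qed

\section{Proof of Theorem \ref{counter}}

All our functions depend only on $(t,x,y_1,y_2)$, so we may take $n=4$. The notation of \S\S3--5 is not used in this section.

\subsection{The Scales}
Since $1/\beta<(2r-2)/(2r-1)$, we can choose $0<a<b<1$ such that
\begin{equation}\label{ab}
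b\beta>1+a,\qquad(2r-1)(1-b)>1+a .
\end{equation}
We set
$$
s=t+x^2/2,\qquad\sigma=s^{-1/a},\qquad\Psi(s)=-\exp(\sigma^b).
$$
The solution will be roughly of size $e^{\Psi(s)}$ for $s>0$. For real $k\ge1$, let $s_k=k^{-a}$ and
\begin{gather*}
T_k=ak^{-1-a},\qquad\eta_k=bk^{b-1},\qquad L_k=(\eta_kT_k)^{1/2},\qquad\rho_k=k^{-b\beta},\\
\tau_k=\Psi'(s_k)=e^{k^b}\eta_k/T_k,\qquad\nu_k=\tau_kL_k^2=\eta_k^2e^{k^b},\qquad\Lambda_k=T_k/\rho_k .
\end{gather*}
By \eqref{ab}, as $k\to\infty$ we have
\begin{equation}\label{scales}
\rho_k\ll T_k\ll L_k\ll\eta_k\ll1,\qquad\eta_k^r\ll L_k,\qquad\log\tau_k\ll\nu_k .
\end{equation}
Moreover, $ds_k/dk=-T_k$, and for complex $s$ with $|s-s_k|=\ord(T_k)$,
\begin{equation}\label{psi2}
\Psi''(s)=-\nu_kT_k^{-2}(1+o(1)).
\end{equation}

We fix a large integer $k_0$, and let $j=(k,l)\in\Z^2$ run over the indices with $k\ge k_0$ and $|l|L_k\le1$. We set $x_j=lL_k$ and
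$$
X_j=\frac{x-x_j}{L_k},\qquad S_j=\frac{s-s_k}{T_k}-\frac{\eta_k}2X_j^2 .
$$
Observe that $T_kS_j=t+x_jx-s_k-x_j^2/2$ is an affine function.

\subsection{Gaussian Beams}
For $\tau>0$, the function $\exp\tau(At+A'x+iy_1+ix_jy_2)$ is annihilated by $P_0$ if and only if
$$
(A^2+A'^2-1-x_j^2)^r+i(-1)^{r-1}(A'-x_jA)=0 .
$$
Put $A=1+i\lambda$ and $A'=x_jA+f$. For $f=0$, the left-hand side is $\ord(\lambda^r)$. Since $r\ge2$, its derivative in $f$ at $\lambda=f=0$ is $\pm i$. Hence there is a solution $f(x_j,\lambda)=\ord(\lambda^r)$, holomorphic in a fixed disc around $\lambda=0$, uniformly for $|x_j|\le1$. By \eqref{scales}, the functions $f_j(\zeta)=f(x_j,2\eta_k\zeta)/L_k$ tend to $0$ uniformly on $|\zeta|\le30$ as $k\to\infty$. We define
\begin{align*}
e_j&=\exp\big(\Psi(s_k)+\tau_kT_kS_j+i\tau_k(y_1+x_jy_2)\big),\\
I_j(S,X)&=\Big(\frac{\nu_k}\pi\Big)^{1/2}\int_{-10}^{10}e^{\nu_k(2iS\zeta-\zeta^2+Xf_j(\zeta))}d\zeta,\qquad w_j=e_j\,I_j(S_j,X_j).
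\end{align*}
Since $\nu_k=\tau_k\eta_kT_k=\tau_kL_k^2$, the function $w_j$ is a superposition of the previous exponentials, with $\tau=\tau_k$ and $\lambda=2\eta_k\zeta$. Therefore $P_0w_j=0$.

In the next lemma, $|(S,X)|=\max(|S|,|X|)$ on $\C^2$.

\begin{lem}\label{beam}
As $k\to\infty$, and uniformly in $l$, one has
\begin{equation}\label{laplace}
\log\big|e^{\nu_kS^2}I_j(S,X)\big|=o(\nu_k)\qquad\mbox{for }|(S,X)|\le3 .
\end{equation}
Moreover, there are polynomials $Q_j(S,X)$ such that
\begin{gather}
|Q_j|\le e^{o(\nu_k)}\max(1,|(S,X)|/3)^{\nu_k}\quad\mbox{on }\C^2,\label{Q1}\\
|e^{\nu_kS^2}I_jQ_j-1|\le e^{-\nu_k}\quad\mbox{for }|(S,X)|\le1 .\label{Q2}
\end{gather}
\end{lem}

\begin{proof}
The phase $\varphi(\zeta)=2iS\zeta-\zeta^2+Xf_j(\zeta)$ has a critical point $\zeta_c=iS+o(1)$, with $\varphi(\zeta_c)=-S^2+o(1)$. On $|\zeta|\le20$, we have $\varphi(\zeta)-\varphi(\zeta_c)=-(1+o(1))(\zeta-\zeta_c)^2$. We replace $[-10,10]$ by the horizontal segment through $\zeta_c$ and two vertical segments. On the latter, $|\re(\zeta-\zeta_c)|\ge6$ and $|\im(\zeta-\zeta_c)|\le4$, so their relative contribution is exponentially small. Hence $I_j=e^{\nu_k\varphi(\zeta_c)}(1+o(1))$, which gives \eqref{laplace}.

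Let $Q_j$ be the Taylor polynomial of degree $[\nu_k]$ of $e^{-\nu_kS^2}/I_j$ at the origin. By \eqref{laplace} and Cauchy's inequality, the homogeneous part of degree $p$ of this function is bounded by $e^{o(\nu_k)}(|(S,X)|/3)^p$, uniformly in $p$. Summing over $p\le\nu_k$ gives \eqref{Q1}. Summing over $p>\nu_k$ gives \eqref{Q2}, because $3>e$.
\end{proof}

The entire function
$$
v_j=e_j^{-1}e^{\nu_kS_j^2}Q_j(S_j,X_j)
$$
will serve as a substitute for $1/w_j$.

\subsection{Holomorphic Cut-off Functions}
For real $k$, consider the entire function
$$
H_k(z)=\frac12+\kappa_k\int_0^ze^{-\Lambda_k\nu_k(\cosh\theta-1)}d\theta,
$$
where $\kappa_k=\ord((\Lambda_k\nu_k)^{1/2})$ is chosen so that $H_k(-\infty)=0$ and $H_k(+\infty)=1$. We integrate along a horizontal half-line, and use $\cosh(\xi+\theta)\ge\cosh\xi+\theta^2/2$ for $\xi,\theta\ge0$. This gives, for $|\im z|\le1$,
\begin{equation}\label{step}
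|H_k(z)-1_{\re z>0}|\le C\exp\big(-\Lambda_k\nu_k(\cosh(\re z)\cos(\im z)-1)\big).
\end{equation}
On all of $\C$, we have the rough bound
\begin{equation}\label{rough}
|H_k(z)|\le\exp(C\Lambda_k\nu_ke^{|z|}).
\end{equation}
For $\epsilon=(\epsilon_1,\epsilon_2)\in\{\pm1\}^2$, we set
\begin{align*}
\chi_j&=\big[H_k(\sigma-k+1)-H_k(\sigma-k-1)\big]\big[H_k(X_j+1)-H_k(X_j-1)\big],\\
\pi_{j,\epsilon}&=\epsilon_1\epsilon_2\big[H_k(\sigma-k)-H_{k+\epsilon_1/2}(\sigma-k-\tfrac{\epsilon_1}2)\big]\big[H_k(X_j)-H_k(X_j-\tfrac{\epsilon_2}2)\big].
\end{align*}
Thus $\chi_j$ imitates the indicator function of the square $|\sigma-k|,|X_j|\le1$. Similarly, $\pi_{j,\epsilon}$ imitates that of the square where $\epsilon_1(\sigma-k)$ and $\epsilon_2X_j$ lie in $[0,\frac12]$. Our solution is
$$
u=\sum_ju_j,\qquad u_j=\chi_jw_j\qquad(s>0).
$$

Since $u$ may have zeros, we cannot divide $P_0u$ by $u$. We use instead the fact that $u_j$ depends on $y$ only through $e^{i\tau_k(y_1+x_jy_2)}$. The operator
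$$
R_{j,\epsilon}=\frac{D_{y_1}-\tau_{k+\epsilon_1}}{\tau_k-\tau_{k+\epsilon_1}}\cdot\frac{D_{y_2}-\tau_k(x_j+\epsilon_2L_k)}{-\epsilon_2\tau_kL_k}
$$
has coefficients $\ord(\tau_k^2)$ and leaves $u_j$ unchanged. It annihilates $u_{(k,l+\epsilon_2)}$ and all the $u_{(k+\epsilon_1,l')}$. We set
\begin{equation}\label{bezout}
\cB=\sum_{j,\epsilon}\pi_{j,\epsilon}\,v_j\,R_{j,\epsilon}=\sum_{\gamma\in\{0,1\}^2}B_\gamma D_y^\gamma,
\end{equation}
and we are going to show that $\cB u$ is close to $1$.

\subsection{Estimates in a Complex Neighborhood}
Let $z_0=(t_0,x_0,y_0)$ be a real point with $|x_0|\le1/2$, at which $s$ is positive and $\sigma$ has a large value $\sigma_0$. We write $\tau,\nu,\rho,\Lambda$ for the parameters of index $\sigma_0$. Let $\D\subset\C^4$ be the polydisc of center $z_0$ and radius $\rho$, and let $\D'$ be the one of radius $\rho/2$. We set
$$
E=\exp\big(\Psi(s)+i\tau(y_1+x_0y_2)\big),\qquad d_j=\max\big(|\sigma_0-k|,|X_j(z_0)|\big).
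$$
All the estimates below hold as $\sigma_0\to\infty$, uniformly with respect to $z_0$. A quantity is called {\it negligible} if it is $\ord(e^{-M\nu})$ on $\D$ for every $M$.

On $\D$ we have $|s-s(z_0)|\le2\rho$. By \eqref{scales}, it follows that
\begin{equation}\label{osc}
\sigma-\sigma_0=\ord(1/\Lambda),\qquad X_j-X_j(z_0)=\ord(1/\Lambda)\quad\mbox{if }k\le2\sigma_0 .
\end{equation}

\begin{lem}\label{near}
{\rm (i)} If $d_j\le3$, each function $H$ occurring in $\chi_j$ or $\pi_{j,\epsilon}$ is bounded by $e^{o(\nu)}$ on $\D$. If its argument at $z_0$ is $\ge1/100$ (resp. $\le-1/100$), it differs from $1$ (resp. $0$) by a negligible quantity.

{\rm (ii)} If $d_j\le2$, then on $\D$,
$$
|w_j/E|\le e^{\nu(-d_j^2/2+o(1))},\qquad|v_jE|\le e^{\nu(d_j^2+o(1))}.
$$

{\rm (iii)} The following series converges uniformly on $\D$, and is negligible:
$$
\sum_{d_j\ge2}\sum_\epsilon\tau_k^2\big(|u_j/E|+|\pi_{j,\epsilon}|+|\pi_{j,\epsilon}v_jE|\big).
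$$
\end{lem}

\begin{proof}
The parameters $T,\eta,L,\rho,\tau,\nu,\Lambda$ have logarithmic derivatives $\ord(\eta_k)$ with respect to $k$. Hence their values at $k$ and at $\sigma_0$ have a ratio $1+o(1)$ when $d_j$ is bounded. If $k_0$ is large, this ratio lies between $e^{-d_j/100}$ and $e^{d_j/100}$ for every $j$.

Part (i) follows from \eqref{step} and \eqref{osc}, since $\Lambda\to\infty$ and $\Lambda\nu\cdot\Lambda^{-2}=o(\nu)$.

Next, we have
\begin{equation}\label{ratio}
\begin{split}
\log|e_j/E|={}&\re\big[\Psi(s_k)+\tau_k(s-s_k)-\Psi(s)\big]-\nu_k\re X_j^2/2\\
&-(\tau_k-\tau)\im y_1-(\tau_kx_j-\tau x_0)\im y_2 .
\end{split}
\end{equation}
Suppose $d_j\le2$, and put $S=k-\sigma_0$ and $X=X_j(z_0)$. On $\D$, both $(s-s_k)/T_k$ and $S_j$ equal $S+o(1)$, and $X_j=X+o(1)$. By \eqref{psi2}, the bracket in \eqref{ratio} is $\nu(S^2/2+o(1))$. The second line is $\ord(\tau_k(\eta_k+L_k)\rho)=\ord(\nu/\Lambda)$. Therefore
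$$
\log|e_je^{-\nu_kS_j^2}/E|=-\nu\big((S^2+X^2)/2+o(1)\big).
$$
Since $d_j^2\le S^2+X^2\le2d_j^2$, part (ii) follows from \eqref{laplace} and \eqref{Q1}.

For general $j$, put $\Gamma=(1+d_j)e^{d_j/25}$. The bounds on the ratios show that, on $\D$,
$$
|s-s_k|\le CT_k\Gamma,\qquad|X_j|\le C\Gamma,\qquad|S_j|\le C\Gamma^2 .
$$
They also show that the second line of \eqref{ratio} is $\ord(\nu_k\Gamma)$, and that $|\Psi''|\le C\nu_kT_k^{-2}\Gamma$ along the broken line from $s_k$ to $s(z_0)$ to $s$. By the definition of $I_j$ and \eqref{Q1}, we obtain
\begin{equation}\label{crude}
\tau_k^2\big(1+|w_j/E|+|v_jE|\big)\le\exp(C\nu_k\Gamma^4)\le\exp(C'\nu_ke^{d_j/2}).
\end{equation}
On the other hand, we claim that for $d_j\ge2$,
\begin{equation}\label{tail}
|\chi_j|+|\pi_{j,\epsilon}|\le\exp(-c\Lambda_k\nu_ke^{d_j})\quad\mbox{on }\D .
\end{equation}
If $k\le2\sigma_0$, we use \eqref{step} and \eqref{osc}. The factor corresponding to the variable that realizes $d_j$ satisfies such a bound, and the other one is at most $C\exp(C\Lambda_k\nu_k/\Lambda^2)$. If $k>2\sigma_0$, then $k-\sigma_0>k/2$, while $|X_j|\le2/L_k=o(k)$ on $\D$ because $a<b$. Hence $d_j=k-\sigma_0>\sigma_0$ and $|X_j|+1\le d_j/2$. We then apply \eqref{step} to the first factor and \eqref{rough} to the second one. This proves \eqref{tail}.

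The constants in \eqref{crude} and \eqref{tail} do not depend on $k_0$, which we take so large that $c\Lambda_k\ge2C'$ for $k\ge k_0$. Each term in (iii) is then at most
$$
\exp(-\tfrac c2\Lambda_k\nu_ke^{d_j})\le\exp(-\tfrac c2\Lambda\nu e^{d_j/2}).
$$
There are at most $(2M+1)^2$ indices with $d_j\le M$, and (iii) follows.
\end{proof}

In particular, $u$ and the $B_\gamma$ are holomorphic on $\D$.

\begin{prop}\label{key}
On $\D'$, one has
$$
|P_0u/E|\le e^{-\nu/3},\qquad|B_\gamma E|\le e^{0.27\nu},\qquad|\cB u-1|\le1/2 .
$$
\end{prop}

\begin{proof}
The first derivatives of $\log E$ are $\ord(\tau)$ on $\D$, and $1/\rho\le\tau=e^{o(\nu)}$. By Cauchy's inequalities, for $g$ holomorphic and $\alpha$ fixed,
\begin{equation}\label{cauchy}
\sup_{\D'}|\partial^\alpha g/E|\le e^{o(\nu)}\sup_\D|g/E| .
\end{equation}
If $d_j\le7/8$, then $\chi_j-1$ is negligible. By Lemma \ref{near}, the function $g=u-\sum_{d_j\le7/8}w_j$ thus satisfies $|g/E|\le e^{\nu(-49/128+o(1))}$ on $\D$. Since $P_0u=P_0g$ and $49/128>1/3$, the first estimate follows. In the same way,
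\begin{equation}\label{sizeu}
|\partial^\alpha u/E|\le e^{o(\nu)}\quad\mbox{on }\D' .
\end{equation}

Call $(j,\epsilon)$ {\it active} if $\epsilon_1(\sigma_0-k)$ and $\epsilon_2X_j(z_0)$ both lie in $[-0.01,0.51]$. By Lemma \ref{near} and \eqref{sizeu}, the other pairs give a negligible contribution to $B_\gamma E$, to $\sum\pi_{j,\epsilon}$ and, on $\D'$, to $\cB u$. The number of active pairs is bounded, and they satisfy $d_j^2\le0.2601$. This gives the second estimate.

Let $(j,\epsilon)$ be active. Every $j'\ne j$ with $R_{j,\epsilon}u_{j'}\ne0$ has $d_{j'}\ge0.99$. By Lemma \ref{near}, it follows that $R_{j,\epsilon}u=u_j+\ord(e^{-\nu/3}|E|)$. Moreover, $v_ju_j=\chi_jv_jw_j=1+\ord(e^{-\nu/2})$ by \eqref{Q2}. Hence
$$
\cB u=\sum_{d_j\le3}\sum_\epsilon\pi_{j,\epsilon}+\ord(e^{-\nu/20}).
$$
All the pairs $(k,l)\in\Z^2$ with $d_j\le3$ occur here, because $|x_0|\le1/2$ and $\sigma_0$ is large. For fixed $k$, the sum over $(l,\epsilon_2)$ telescopes. By Lemma \ref{near} (i), its two extreme terms equal $1$ and $0$ up to negligible quantities. The same then holds for the sum over $(k,\epsilon_1)$. Thus $\cB u=1+\ord(e^{-\nu/20})$.
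\end{proof}

\subsection{The Coefficients}
Let $\Omega=\{|x|<1/2,\ s<s_*\}$, with $s_*>0$ small. For $0<s<s_*$ we define
$$
c_\gamma=\frac{B_\gamma\,P_0u}{\cB u},
$$
so that $\sum c_\gamma D_y^\gamma u=P_0u$ by \eqref{bezout}. For $s\le0$ we set $u=c_\gamma=0$.

By Proposition \ref{key}, $c_\gamma$ is holomorphic and bounded by $2e^{-\nu/20}$ on $\D'$. Put $\lambda=\sigma_0^b$. Then $1/\rho=\lambda^\beta$ and $\nu\ge40e^{\lambda/2}$, and Cauchy's inequalities give, for $|\alpha|=p$,
$$
|\partial^\alpha c_\gamma(z_0)|\le2^{p+1}p!\,\lambda^{\beta p}\exp(-e^{\lambda/2})\,e^{-\nu/40}.
$$
If $\lambda\le4\log(p+e)$, then $\lambda^{\beta p}\le4^{\beta p}g_p^p$. Otherwise $e^{\lambda/2}\ge p\,e^{\lambda/4}$, and $\lambda^{\beta p}\exp(-e^{\lambda/2})\le C^p$. In both cases,
$$
|\partial^\alpha c_\gamma(z_0)|\le C^{p+1}M_p\,e^{-\nu/40}.
$$
Thus all the derivatives of $c_\gamma$ tend to $0$ as $s\to0_+$, and $c_\gamma\in\E^\beta(\Omega)$.

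At the point $z_0$ we have $|E|=e^{\Psi}$ and $\nu=o(|\Psi|)$. By \eqref{sizeu}, all the derivatives of $u$ also tend to $0$ as $s\to0_+$. Hence $u$ is a smooth solution in $\Omega$, and $u\in\E^\beta(\Omega)$ by Theorem \ref{reg}. Finally, $\cB u$ has no zero in $\Omega\cap\{s>0\}$, so $u$ vanishes on no open subset of this region. Theorem \ref{counter} is proved. \qed

\section{Appendix}

\subsection{Weighted Fourier Estimates}
We use the notation $B$ and $\hat f$ of \S4.

\begin{lem}\label{fourier}
For every $\Lambda>0$ there is an $\varepsilon>0$ with the following property. Let $f$ be supported in $B$, with $|\partial^\alpha f|\le C_*\varepsilon^{|\alpha|}M_{|\alpha|}$ for all $\alpha$, and let $\rho=\Lambda(\log\tau)^{-\beta}$. Then, for $\tau\ge\tau_0(\Lambda,C_*)$,
$$
\int\sup_t|\hat f(\eta,t)|\,e^{\rho\min(\tau,|\eta|)}d\eta\le1+C_n\|f\|_{C^n},
$$
where $C_n$ depends only on the dimension.
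\end{lem}

\begin{proof}
We have $|\hat f|\le C\|f\|_{C^n}(1+|\eta|)^{-n}$, so the region $|\eta|\le1/\rho$ contributes at most $C_n\|f\|_{C^n}$. In the remaining region $|\eta|$ is large, and we set $\omega=|\eta|(\log|\eta|)^{-\beta}$. Since $\omega$ increases and $\omega/|\eta|$ decreases with $|\eta|$, we have $\rho\min(\tau,|\eta|)\le\Lambda\omega$. Integration by parts gives
$$
|\hat f(\eta,t)|\le C_*\big(\sqrt n\,\varepsilon kg_k/|\eta|\big)^k
$$
for all $k$. We take $k=\lceil2\Lambda\omega\rceil$, so that $kg_k\le3\Lambda|\eta|$. With $\varepsilon=(3e\sqrt n\Lambda)^{-1}$, we get $|\hat f|\le C_*e^{-2\Lambda\omega}$. The region $|\eta|\ge1/\rho$ thus contributes at most $C_*\int_{|\eta|\ge1/\rho}e^{-\Lambda\omega}d\eta$, which tends to $0$ as $\tau\to\infty$.
\end{proof}

\subsection{Rescaling}

\begin{lem}\label{rescale}
Let $a$ belong to $\E^\beta$ near $0$, let $X$ be the chart \eqref{chart}, and let $Q$ be a polynomial in $(y,O)$. For every $\varepsilon>0$ there are $R_0$ and $C_*$ such that $Q\cdot(a\circ X)$ satisfies \eqref{small} for all $R\le R_0$ and all $O$.
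\end{lem}

\begin{proof}
To compute a derivative of order $k$ at $y\in B$, we may replace $a$ by its Taylor polynomial of degree $k$ at $X(y)$. Since $g_k$ increases with $k$, this polynomial is bounded, uniformly in $k$, on the complex ball of center $X(y)$ and radius $c/g_k$. The map $X$ sends the polydisc of center $y$ and radius $c'/(1+Rg_k)$ into this ball. By Cauchy's inequalities, the derivative is bounded by $C^{k+1}k!(1+Rg_k)^k$. If $CR\le\varepsilon/2$, then $C(1+Rg_k)\le\varepsilon g_k$ as soon as $g_k\ge2C/\varepsilon$. The finitely many other values of $k$ are absorbed in $C_*$.
\end{proof}

\end{document}
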